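# High-dimensional first-passage percolation: accessibility thresholds, the limit shape, and covering times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting first-passage time on the Cartesian powers of every finite graph, directed or not. The limit is given by an entropy formula and is the same for site and bond weights. This gives the sharp accessibility threshold of the House-of-Cards fitness landscape for every allele graph, including those for which the first moment predicts the wrong value. The same method determines the limit shape on $\mathbb Z^d$ as $d\to\infty$, uniformly in all directions. Finally, we determine the covering time of Richardson's model on the hypercube, for which Fill and Pemantle gave bounds in 1993, and on every connected undirected Cartesian power.

## 1. Results

Graphs have no loops or parallel edges and may be directed. Put i.i.d. nonnegative weights with distribution function $F$ on the edges (the *bond model*) or on the vertices (the *site model*). Let $T(u,v)$ be the least total weight of a path from $u$ to $v$. In the site model the two endpoints are not counted.

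Let $\mathcal F$ be the class of $F$ with $F(x)/x\to1$ as $x\downarrow0$. It contains $\mathrm{Exp}(1)$ and $U(0,1)$. We write $H$ for Shannon entropy with natural logarithms, and "whp" for "with probability tending to 1".

If $G$ has vertex set $V$, its Cartesian power $G^n$ has vertex set $V^n$, and a step moves one coordinate along an edge of $G$. We write $x^i$ for the $i$th coordinate of $x\in V^n$. The *type* $\pi_{uv}$ of $u,v\in V^n$ is the empirical law of the pairs $(u^i,v^i)$.

### 1.1 Accessibility thresholds

In the House-of-Cards model the vertices of $G^n$ have i.i.d. $U(0,1)$ fitnesses. A vertex $v$ is *accessible* from $u$ if fitness increases along some path from $u$ to $v$. Martinsson [M15, Theorem 1.4] proved that, on any graph, if $u$ has fitness $1-\beta$ and $v$ has fitness $1$, then
$$\mathbb P(v\text{ is accessible from }u)=\mathbb P(T(u,v)\le\beta),\tag{1}$$
where $T$ refers to the site model with uniform weights.

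The threshold in $\beta$ is known for the directed hypercube [HM] and the undirected hypercube [BBS, M15, L]. For general $G$ there is a first-moment lower bound, and two results about it.

- For bond weights, Martinsson [M18] characterized when the bound is sharp. He found numerically that it fails already for a graph with four vertices.
- For accessibility, Schmiegelt and Krug [SK] located the critical window in the "regular" case, and showed that the probability is bounded away from zero above it. In the "irregular" case they showed that the threshold, if it exists, exceeds the bound.

When the bound is not sharp, these papers leave open both the existence and the value of the limit.

Let $G$ be finite with adjacency matrix $A$, and put $m_s(a,b)=(e^{sA})_{ab}$. Let $\pi$ be a law on pairs $(a,b)$ with $b$ reachable from $a$. An *$M$-chain* is a random sequence $Y=(Y_0,\dots,Y_M)$ in $V$ with $(Y_0,Y_M)\sim\pi$ and each $Y_j$ reachable from $Y_{j-1}$. It need not be Markov.

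For $I\subseteq[M]=\{1,\dots,M\}$, write $Y_I=((Y_{j-1},Y_j))_{j\in I}$ and
$$\Psi_I(Y,t)=H(Y_I\mid Y_0,Y_M)+\sum_{j\in I}\mathbb E\log m_{t/M}(Y_{j-1},Y_j).$$
Define
$$t_M(\pi)=\inf\{t>0:\text{ some $M$-chain has }\Psi_I(Y,t)\ge0\text{ for all }I\},\qquad \tau(\pi)=\sup_M t_M(\pi).$$

**Theorem 1.** *Let $G$ be any finite graph, and let $v_n$ be reachable from $u_n$ in $G^n$. Suppose $\pi_{u_nv_n}\to\pi$, where $\pi$ is not concentrated on the diagonal. Then for every $F\in\mathcal F$, in both the site and the bond model,*
$$T(u_n,v_n)\to\tau(\pi)\quad\text{in probability.}$$
*Moreover, $0\le\tau(\pi)-t_M(\pi)\le CM^{-1/4}$ with $C=C(G,\pi)$.*

The number $t_1$ is the first-moment bound. Roughly, $e^{n\Psi_I}$ counts the expected path fragments over the time blocks in $I$ whose coordinates have statistics $Y$. The theorem says that a path exists as soon as none of its fragments is exponentially unlikely. Each $\Psi_I$ is concave in the law of $Y$, so $t_M$ is determined by finite-dimensional convex feasibility problems.

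**Corollary 2.** *In the setting of Theorem 1, give $u_n$ fitness $1-\beta$ and $v_n$ fitness $1$. The probability that $v_n$ is accessible from $u_n$ tends to $1$ if $\beta>\tau(\pi)$, and to $0$ if $\beta<\tau(\pi)$.*

*If $G$ is strongly connected, $|V|\ge2$, and the letter frequencies of $u_n$ tend to $\nu$, then in the unconditioned landscape the global maximum is accessible from $u_n$ with probability tending to $(1-\tau(\nu\otimes\mathrm{unif}))_+$.*

This follows from Theorem 1 and (1), since the global maximum is at a uniformly random vertex.

### 1.2 The limit shape on $\mathbb Z^d$

For $F\in\mathcal F$ with finite mean, let $\mu(y)=\lim_k \mathbb E\,T(0,\lfloor ky\rfloor)/k$ be the time constant on $\mathbb Z^d$. By the shape theorem [R, CD81], the ball $\{x:T(0,x)\le t\}$, rescaled by $t$, converges to the convex body $\mathcal B_d=\{\mu\le1\}$.

Kesten [K] studied $\mathcal B_d$ for large $d$. To my knowledge, sharp asymptotics are known in two directions, for bond weights.

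- Along an axis, $\mu(e_1)\sim(\log d)/2d$. This is due to Dhar [D88] for exponential weights and to Auffinger and Tang [AT] more generally.
- Along the diagonal, $\mu(1,\dots,1)\to0.3313\ldots$. The lower bound is in [D86, CEG, AT] and the upper bound in [M18].

Define
$$\mathcal K_d=\Big\{y\in\mathbb R^d:\ \sum_{i=1}^d\Big(y_i\operatorname{arsinh}\frac{y_i}2-\sqrt{4+y_i^2}\Big)\le0\Big\}.$$

**Theorem 3.** *For exponential weights, in both models, there is an absolute constant $C$ such that for all large $d$,*
$$(1-Cd^{-1/4}\log d)\,\mathcal K_d\subseteq\mathcal B_d\subseteq\mathcal K_d .$$
*For every $F\in\mathcal F$ with finite mean, $(1-o(1))\mathcal K_d\subseteq\mathcal B_d\subseteq(1+o(1))\mathcal K_d$.*

The outer inclusion is the classical branching bound; the inner one is new. Even on the axis it refines Dhar's result: for exponential weights,
$$\mu(e_1)=\frac{\log d-\log\log d+\log2-1+o(1)}{2d}.$$

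### 1.3 Covering times

Richardson's model is the bond model with exponential weights. Its covering time from $u$ is $\max_vT(u,v)$.

On the hypercube, Fill and Pemantle [FP] proved the asymptotic lower bound $1.414\ldots$. The best upper bound I know is $1.574\ldots$, which combines Bollobás–Kohayakawa [BK] with Martinsson [M16]. The same two papers bound the diameter $\max_{u,v}T(u,v)$ by $2.267\ldots$. See [Z] for a recent comparison with branching models.

For a law $\nu$ on $V$, let $\deg\nu=\sum_a\nu(a)\deg_G(a)$. Let $\pi^1,\pi^2$ be the marginals of $\pi$, and put
$$\mathsf c(\nu)=\max_{\pi:\ \pi^1=\nu}\Big[\tau(\pi)+\frac{H(\pi)-H(\nu)}{\deg\pi^2}\Big].$$

**Theorem 4.** *Let $G$ be finite, connected and undirected, with $|V|\ge2$. If the letter frequencies of $u_n$ tend to $\nu$, then in Richardson's model on $G^n$, in probability,*
$$\max_vT(u_n,v)\to\mathsf c(\nu),\qquad \max_{u,v}T(u,v)\to\max_{\nu'}\Big[\mathsf c(\nu')+\frac{H(\nu')}{\deg\nu'}\Big].$$
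*On the hypercube the covering time tends to*
$$\mathsf c=\max_{0\le x\le1}\big[\vartheta(x)-x\log x-(1-x)\log(1-x)\big]\approx1.435,$$
*where $(\sinh\vartheta(x))^x(\cosh\vartheta(x))^{1-x}=1$. The diameter tends to $\mathsf c+\log2\approx2.128$.*

### 1.4 Sources of ideas

Second moments for high-dimensional paths go back at least to [CD83]. Variance reduction near the endpoints, and delaying a vertex by slowing all its edges, are ideas from [FP]. Martinsson [M18] discovered that sub-intervals of a path can obstruct the first moment. Requiring every fragment to be likely is the expectation-threshold principle [KK]. Disjoint subcubes and quantile couplings are used in [M15] and [M18] respectively.

The main new step is to run the second moment over a law on paths chosen by entropy optimization, using paths that are shortest paths on short time scales.

## 2. Three lemmas

In this section the weights are exponential. Put independent rate-one Poisson clocks on the directed edges (bond model) or on the vertices (site model).

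A *timed path* consists of an initial vertex $x_0$ and *points* $(x_1,s_1),\dots,(x_\ell,s_\ell)$, where $x_0\to\dots\to x_\ell$ is a path and $s_1<\dots<s_\ell$. Vertices may repeat. The timed path is *open* if, for each $i\ge1$, the clock of the edge $x_{i-1}x_i$, respectively of the vertex $x_i$, rings at time $s_i$. It is *direct* if $\ell=\operatorname{dist}(x_0,x_\ell)$, the graph distance.

Let $\mathcal R_t$ be the set reached from a given finite set by open paths in $[0,t]$. In the bond model a vertex joins $\mathcal R_t$ at a rate equal to its number of in-neighbours in $\mathcal R_t$. In the site model it joins at rate 1 whenever that number is positive. Two standard facts follow.

- By memorylessness, the process started from $u$ has the law of the first-passage ball around $u$, with the terminal vertex weight counted in the site model. So $T(u,v)$ is distributed as the hitting time of $v$ in the bond model, and of the set of in-neighbours of $v$ in the site model.
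- By comparison of rates, the bond process dominates the site process.

The *volume* $d\gamma$ on timed paths is counting measure on vertex sequences times Lebesgue measure on the times. For paths required to contain a given set $S$ of points, we use Lebesgue measure on the remaining times only.

**Lemma 5.** *In the site model, let $f$ be a probability density on timed paths, and let $\rho(S)$ be the integral of $f$ over the paths containing $S$. The probability that no path with $f>0$ is open is at most*
$$\sup_{\gamma:\,f(\gamma)>0}\ \sum_{\emptyset\ne S\subseteq\gamma}\rho(S).$$

*Proof.* Let $Z=\sum_{\gamma\text{ open}}f(\gamma)$. The Mecke formula gives $\mathbb EZ=1$. Classifying pairs of open paths by their set of common points, it also gives
$$\mathbb EZ^2=\int f(\gamma)\sum_{S\subseteq\gamma}\rho(S)\,d\gamma .$$
Since $\rho(\emptyset)=1$, Chebyshev's inequality finishes the proof. ∎

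Let $\Delta$ bound the in- and out-degrees of $G$. The next lemma also applies to $G=\mathbb Z$.

**Lemma 6.** *Let $\gamma$ be a direct path in $G^n$ with $\ell$ points, in a time interval of length $h\le1/(2\Delta)$. For nonempty $S\subseteq\gamma$, let $w(S)$ be the volume of the direct paths that run from the first point of $S$ to the last and contain $S$. Then*
$$\sum_{\emptyset\neq S\subseteq\gamma}w(S)\le\ell^2e^{6\Delta^2h\ell}.$$

*Proof.* Suppose two consecutive points of $S$ are $r$ steps apart on $\gamma$. Their distance is $r$, and at most $r!\Delta^r$ shortest paths join them, each with $r-1$ free times. The connecting volume is therefore $1$ if $r=1$, and at most $r\Delta^rh^{r-1}$ otherwise. These bounds sum to
$$1+\Delta\big((1-\Delta h)^{-2}-1\big)\le1+6\Delta^2h.$$
There are at most $\ell$ choices each for the first point and for $|S|$. So the total is at most $\ell^2(1+6\Delta^2h)^\ell$. ∎

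**Lemma 7.** *Consider either model on the directed cube $\{0,1\}^n$. Let $\delta\le1$ and $k=\lfloor\delta n/16\rfloor\ge1$. With probability at least $1-4/k$, open paths from $0$ reach at least $2^{k-1}$ vertices with exactly $k$ ones by time $\delta$.*

*Proof.* Let $U$ be the set of such vertices that are reached. Choose $W\subseteq[n]$ uniformly, independently of the clocks. Then $\mathbb P(|W|<n/4)\le4/n$.

If $|W|\ge n/4$, walk greedily in the subcube $\{0,1\}^W$, always using the first available ring. The first $k$ waiting times are independent exponentials with rates at least $n/8$. By Chebyshev's inequality their sum exceeds $\delta\ge16k/n$ with probability at most $1/k$.

Thus $U$ meets the subcube with probability at least $1-2/k$. Given the clocks, this event has probability at most $|U|2^{-k}$. Hence $\frac12\mathbb P(|U|<2^{k-1})\le2/k$. ∎

## 3. Proof of Theorem 1

Write $q=|V|$, $u=u_n$ and $v=v_n$. For $x,y\in V^n$ put $m_s(x,y)=\prod_im_s(x^i,y^i)$. This equals $(e^{sA_n})_{xy}$, where $A_n$ is the adjacency matrix of $G^n$. It is the volume of the timed paths from $x$ to $y$ in an interval of length $s$.

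A *skeleton* is a sequence $z=(z_0,\dots,z_M)$ in $V^n$ with each $z_j$ reachable from $z_{j-1}$. We define $z_I$ in the same way as $Y_I$.

### 3.1 Preliminaries

For any $M$-chain and any $h_1,\dots,h_M>0$, nonnegativity of relative entropy gives
$$H(Y\mid Y_0,Y_M)+\sum_j\mathbb E\log m_{h_j}(Y_{j-1},Y_j)\le\mathbb E\log m_{\sum h_j}(Y_0,Y_M)\le\Delta\sum_jh_j.\tag{2}$$
In particular $t_M\ge t_1$. Also $t_1>0$, since $\pi$ has mass off the diagonal.

Next, $t_M\le2q$ for $M\ge q$. To see this, take $q$ consecutive groups of $L=\lfloor M/q\rfloor$ indices. Given its endpoints, let $Y$ follow a fixed shortest path, making its $k$th move at an independent uniform index in the $k$th group. A value of $Y_I$ showing $N$ moves then has conditional probability at most $L^{-N}$. Since $m_h\ge h$ on edges and $m_h\ge1$ on the diagonal, all $\Psi_I(Y,M/L)$ are nonnegative.

### 3.2 The lower bound

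Fix $M$ and $0<t<t_M$, and let $h=t/M$. We claim that
$$F(x)\le x\text{ on }[0,h]\quad\Longrightarrow\quad\mathbb P(T(u,v)\le t)\to0.\tag{3}$$
Under this assumption, induction shows that $k$ distinct weights sum to at most $s\le h$ with probability at most $s^k/k!$.

Traverse a self-avoiding path from $u$ to $v$ of weight at most $t$. Set $z_0=u$, and for $j\ge1$ let $z_j$ be the last vertex reached by time $jh$. After its first and last steps are dropped, the segment from $z_{j-1}$ to $z_j$ has weight at most $h$. Different segments use different weights.

So a given value of $z_I$ arises in this way with probability at most
$$\prod_{j\in I}\sum_{k\ge0}A_n^k(z_{j-1},z_j)\frac{h^{(k-2)_+}}{(k-2)_+!}\le\prod_{j\in I}(m_h+m_h'+m_h'')(z_{j-1},z_j)\le n^{O(1)}\prod_{j\in I}m_h(z_{j-1},z_j).$$
Primes denote derivatives in $h$. The last inequality is the product rule applied to the $n$ factors of $m_h$.

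Let $Y$ have the empirical law of the $n$ sequences $(z_0^i,\dots,z_M^i)$. There are $n^{O(1)}$ possible laws. For some $c>0$ and all large $n$, each of them has a set $I$ with $\Psi_I(Y,t)\le-c$. Otherwise a limit point would be an $M$-chain contradicting $t<t_M$.

By the standard bound on type classes, at most $e^{nH(Y_I\mid Y_0,Y_M)}$ values of $z_I$ are compatible with this law and with $u,v$. A union bound gives $\mathbb P(T\le t)\le n^{O(1)}e^{-cn}$, proving (3).

### 3.3 A criterion for open paths

For $r=\operatorname{dist}(a,b)<\infty$, put $g_h(a,b)=A^r(a,b)h^r/r!$, and extend $g_h$ multiplicatively to $V^n$. Then $g_h(x,y)$ is the volume of the direct paths from $x$ to $y$ in an interval of length $h$.

**Proposition 8.** *Fix $M,h,K$ with $Mh\le K$ and $2\Delta\sqrt h\le1$. Let $Q$ be a law on skeletons. Suppose that every $z$ in its support satisfies $\sum_j\operatorname{dist}(z_{j-1},z_j)\le Kn$, and that the marginals satisfy*
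$$Q(z_I)\le\theta\prod_{j\in I}g_h(z_{j-1},z_j)\qquad\text{for all nonempty }I\subseteq[M].$$
*Then in the site model, with probability at least $1-\theta\, n^{O(M)}e^{C\sqrt h\,n}$, some $z$ in the support has an open path from $z_0$ to $z_M$ in $[0,Mh]$. Here $C$ depends only on $\Delta$ and $K$.*

*Proof.* Call $((j-1)h,jh]$ *block* $j$. Sample $z$ from $Q$, and fill each block $j$ independently with a uniform direct path from $z_{j-1}$ to $z_j$. Let $f$ be the density of the resulting path. Its restriction to the blocks in a nonempty set $I$ has density $Q(z_I)/\prod_{j\in I}g_h(z_{j-1},z_j)\le\theta$.

Fix $\gamma$ with $f(\gamma)>0$ and a nonempty $S\subseteq\gamma$. Let $S_j$ be the part of $S$ in block $j$, and let $J=\{j:S_j\neq\emptyset\}$. Call consecutive elements $j<j'$ of $J$ *close* if $(j'-j)h\le\sqrt h$. Form $I$ by adding to $J$ all blocks between close pairs. Then $I$ has at most $1+K/\sqrt h$ maximal runs of consecutive blocks.

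Integrating out the blocks outside $I$ shows that $\rho(S)$ is at most $\theta$ times the volume of the blockwise direct paths on $I$ that contain $S$. This volume splits into three kinds of factors.

1. From the first to the last point of $S_j$, the factor is $w(S_j)$.

2. For a close pair, let $x$ be the vertex of the last point of $S_j$ and $y$ that of the first point of $S_{j'}$. The two points are separated by a time $\sigma\le2\sqrt h$. As $G$ has no loops, every entry of $\mathrm{Id}+\sigma A$ is at most 1, so $m_\sigma(a,b)\le1+\Delta^2\sigma^2$ for all $a,b\in V$. The factor is therefore at most
$$\sum_{y'\to y}m_\sigma(x,y')\le\Delta n\,e^{\Delta^2\sigma^2n}.$$
These time intervals are disjoint, so $\sum\sigma^2\le2K\sqrt h$.

3. In each run, the part before the first point of $S$ contributes at most $\Delta n\,e^{\Delta nh}$, including the choice of initial vertex. The part after the last point contributes at most $e^{\Delta nh}$.

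Multiplying,
$$\rho(S)\le\theta(\Delta n)^Me^{C\sqrt h\,n}\prod_{j\in J}w(S_j).$$
If $\gamma$ has $\ell_j$ points in block $j$, Lemma 6 gives
$$\sum_S\prod_{j\in J}w(S_j)\le\prod_{j=1}^M\big(1+\ell_j^2e^{6\Delta^2h\ell_j}\big)\le n^{O(M)}e^{6\Delta^2Khn}.$$
Now apply Lemma 5. ∎

### 3.4 The upper bound for exponential weights

Fix a large $M$ and put $h=t_M/M$. By compactness there is an $M$-chain $Y$ with $\Psi_I(Y,t_M)\ge0$ for all $I$. Most coordinates will follow $Y$. A small fraction will be used to create exponentially many starting and finishing points.

Below, the constants $c,C>0$ depend only on $G$ and $\pi$, and $n\to\infty$ with $M$ fixed.

**Step 1: many blocks are busy.** Let $p=\mathbb P(Y_0\ne Y_M)>0$ and $r_j=\mathbb E\operatorname{dist}(Y_{j-1},Y_j)$, so that $\sum_jr_j\ge p$.

For $\kappa\ge1$ we have $\kappa^{\operatorname{dist}(a,b)}m_h(a,b)\le m_{\kappa h}(a,b)$. Together with (2) and $\Psi_{[M]}\ge0$, this gives
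$$\sum_jr_j\log\kappa_j\le\Delta h\sum_j\kappa_j\qquad\text{whenever all }\kappa_j\ge1.$$
Taking $\kappa_j=e$ shows that $\sum_jr_j\le C$.

Let $B=\{j:r_j\ge p/(2M)\}$, so that $\sum_{j\in B}r_j\ge p/2$. Taking $\kappa_j=M/|B|$ on $B$ and $\kappa_j=1$ elsewhere gives $(p/2)\log(M/|B|)\le2\Delta t_M$. Hence $|B|\ge cM$.

Choose subsets $B_1<\dots<B_{2q}$ of $B$, each of size $L=\lfloor|B|/(2q)\rfloor\ge cM$.

**Step 2: the two ends.** Put
$$\varepsilon=C_0M^{-1/4},\qquad\alpha=c_0\varepsilon,\qquad h'=e^\varepsilon h.$$
We will choose $c_0\le1/2$ small and then $C_0$ large. We take $M$ large enough that $\varepsilon\le1$.

For each pair $(a,b)$, declare $\lfloor(1-\alpha)\pi(a,b)n\rfloor$ of the coordinates with $(u^i,v^i)=(a,b)$ to be *main*. The remaining $(\alpha+o(1))n$ coordinates are *spare*. For each spare coordinate fix a shortest path from $u^i$ to $v^i$.

Choose disjoint sets $W,W'$, each consisting of $\lfloor\alpha pn/3\rfloor$ spare coordinates with $u^i\ne v^i$. The first edges of the paths for $W$ span a directed cube with source $u$. The last edges of the paths for $W'$ span a directed cube with sink $v$.

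Use three consecutive time intervals, of lengths $\varepsilon$, $Mh'$ and $\varepsilon$. Apply Lemma 7 to the first cube in the first interval. Apply it to the second cube in the last interval, with time and edges reversed. Whp we get subsets $U,U'$ of the two cubes such that:

- $|U|,|U'|\ge e^{c\alpha\varepsilon n}$;
- every vertex of $U$ is reached from $u$ in the first interval;
- in the last interval, every vertex of $U'$ has an open path to $v$ (bond model) or to an in-neighbour of $v$ (site model).

Condition on the clocks in these two intervals. It remains to join $U$ to $U'$ in the middle interval. By domination, it suffices to do this in the site model.

**Step 3: a random skeleton.** Choose $z_0\in U$ and $z_M\in U'$ uniformly and independently. Given these, the coordinates evolve independently.

- A main coordinate $i$ follows a copy of $Y$ conditioned on $(Y_0,Y_M)=(u^i,v^i)$.
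- A spare coordinate moves from $z_0^i$ to $z_M^i$ along its fixed path. Its $k$th move occurs in an independent uniform block of $B_{q+k}$ if $i\in W$, and of $B_k$ otherwise.

If $j\le\max B_q$, then $z_j$ determines $z_0$, because the coordinates in $W$ have not yet moved. For larger $j$, it determines $z_M$, because those in $W'$ have finished. So for nonempty $I$, the value of $z_I$ determines $z_0$ or $z_M$.

Let $N_I$ be the number of spare moves in the blocks of $I$. Each such move fixes one independent choice among $L$ blocks, and contributes a factor $h'$ to $g_{h'}$. Therefore
$$\frac{\mathbb P(z_I)}{\prod_{j\in I}g_{h'}(z_{j-1},z_j)}\le e^{-c\alpha\varepsilon n}\,(Lh')^{-N_I}\,e^{-\Sigma_I},\tag{4}$$
where
$$\Sigma_I=\sum_{i\text{ main}}\Big(-\log\mathbb P(Y_I=z_I^i\mid Y_0=u^i,Y_M=v^i)+\sum_{j\in I}\log g_{h'}(z^i_{j-1},z^i_j)\Big).$$

**Step 4: checking the criterion.** The power series for $m_h$ gives
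$$\log g_{h'}(a,b)\ge\log m_h(a,b)+(\varepsilon-Ch)\operatorname{dist}(a,b)-Ch^2.$$
Since $\Psi_I\ge0$ and $\sum_j r_j\le C$, it follows that
$$H(Y_I\mid Y_0,Y_M)+\sum_{j\in I}\mathbb E\log g_{h'}(Y_{j-1},Y_j)\ge\varepsilon\sum_{j\in I}r_j-Ch.$$
By the law of large numbers, whp the following hold for all $I$:
$$\Sigma_I\ge\Big(\frac{\varepsilon p|I\cap B|}{4M}-Ch\Big)n,\qquad N_I\le\frac{2\alpha n|I\cap B|}{L},\qquad\sum_j\operatorname{dist}(z_{j-1},z_j)\le Cn.$$
Let $Q$ be the law of $z$ conditioned on this event.

We have $Lh'\ge ct_1$, so on this event $(Lh')^{-N_I}\le\exp(C\alpha n|I\cap B|/M)$. If $c_0$ is small enough, the first term in the bound on $\Sigma_I$ absorbs this factor. By (4), $Q$ then satisfies the hypothesis of Proposition 8 with block length $h'$ and
$$\theta=2\exp(-c\varepsilon^2n+Chn).$$

The failure probability is at most $\exp\big((C-cC_0^2)M^{-1/2}n+o(n)\big)$, which tends to $0$ for large $C_0$. Hence whp
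$$T(u,v)\le e^\varepsilon t_M+2\varepsilon\le t_M+CM^{-1/4}.$$
Since (3) applies to exponential weights for every $M$, this proves Theorem 1 for those weights, including the bound on $\tau-t_M$.

### 3.5 General weights

Let $F\in\mathcal F$ and $\varepsilon>0$. After the weights are multiplied by $1+\varepsilon$, the hypothesis of (3) holds for all large $M$. Since $t_M\to\tau$, the lower bound follows.

For the upper bound, realize the $F$-weights as $\phi(\omega)$, where the $\omega$ are exponential and $\phi(x)=F^{-1}(1-e^{-x})$. Choose $x_0>0$ with $\phi(x)\le(1+\varepsilon)x$ on $[0,x_0]$.

Let $T$ and $\widetilde T$ be the passage times for the weights $\omega$ and $\min(\omega,x_0/2)$. Let $N$ count the weights above $x_0$ on the $\omega$-optimal path. Then
$$Nx_0/2\le T-\widetilde T.\tag{5}$$
The truncated law lies in $\mathcal F$, so the lower bound applies to $\widetilde T$. Hence $T-\widetilde T\to0$ in probability, and $N=0$ whp. On that event the same path has $F$-weight at most $(1+\varepsilon)T$. This proves Theorem 1. ∎

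**Remark (the first-moment case).** Let $X$ be the bridge on $[0,t_1]$ with kernel $m$ and endpoint law $\pi$. Put $\varphi(s,s')=\mathbb E\log m_{s'-s}(X_s,X_{s'})$.

For $Y_j=X_{jt_1/M}$, the Markov property gives $\Psi_I(Y,t_1)=-\sum\varphi(s,s')$, summed over the maximal time intervals $[s,s']$ outside the blocks of $I$. By the equality case of (2), this is the only chain with $\Psi_{[M]}(Y,t_1)\ge0$. As $\varphi$ is continuous, $\tau=t_1$ if and only if $\varphi\le0$. This recovers Martinsson's criterion [M18].

## 4. Proof of Theorem 3

Put $D(\lambda)=2\sum_i\cosh\lambda_i$. Taking the Legendre transform of $2\cosh$ shows that
$$\mathcal K_d=\{y:\lambda\cdot y\le D(\lambda)\text{ for all }\lambda\in\mathbb R^d\}.$$

### 4.1 The outer bound

Let $\hat F$ be the Laplace transform of $F$, and put $c_d=\max\big(1,\sup_{\theta\ge2d}\theta\hat F(\theta)\big)$. Then $c_d\to1$ for $F\in\mathcal F$, and $c_d=1$ for exponential weights.

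Take $c>c_d$ and $\theta=cD(\lambda)$. Summing over self-avoiding paths gives, in either model,
$$\sum_xe^{\lambda\cdot x}\,\mathbb Ee^{-\theta T(0,x)}\le1+\sum_{k\ge1}D(\lambda)^k\hat F(\theta)^{k-1}<\infty.$$
By Jensen's inequality, $\theta\,\mathbb ET(0,x)\ge\lambda\cdot x-O(1)$ uniformly in $x$. Thus $cD(\lambda)\mu(y)\ge\lambda\cdot y$, and $\mathcal B_d\subseteq c_d\mathcal K_d$.

### 4.2 The inner bound for exponential weights

By domination it suffices to treat the site model. Write $\varepsilon_d=d^{-1/4}\log d$.

At a point $y\in\partial\mathcal K_d$, the vector with coordinates $\lambda_i=\operatorname{arsinh}(y_i/2)$ is an outer normal, and $\lambda\cdot y=D(\lambda)=:D$. Every direction occurs as such a normal. Since $\mathcal B_d$ is convex, it suffices to prove
$$\max_{x\in\mathcal B_d}\lambda\cdot x\ge(1-C\varepsilon_d)D.\tag{6}$$

By symmetry assume that all $\lambda_i\ge0$. The inequality $x\sinh x\ge2(\cosh x-1)$ gives $D=\lambda\cdot y\ge2D-4d$. Hence
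$$2d\le D\le4d,\qquad\lambda_i\le\log(4d).$$
Set
$$s=\frac1{10\sqrt d},\qquad a=2d^{1/4}\log(4d),\qquad\delta=200\,d^{-3/4}\log d.$$

By Lemma 7, with probability $1-O(d^{-1/4})$, by time $\delta$ the origin reaches a set $U\subseteq\{0,1\}^d$ with $|U|\ge d^3e^{2a}$. Note that $\lambda\cdot x\ge0$ on $U$. Condition on $U$ and restart time at zero.

Let $(X_t)_{t\le s}$ be a random walk started uniformly in $U$ that jumps by $\pm e_i$ at rate $e^{\pm\lambda_i}$. Its total jump rate is $D$ and its drift is $y$. So
$$\zeta_t=\lambda\cdot(X_t-X_0)-Dt$$
is a martingale, with $\mathbb E\zeta_s^2\le sD\log^2(4d)\le a^2/10$.

Let $\mathcal E$ be the event that the following three conditions hold.

- $\sup_{t\le s}|\zeta_t|\le a$. By Doob's inequality, this fails with probability at most $1/10$.
- There are at most $4\sqrt d$ jumps. By Markov's inequality, this fails with probability at most $1/10$.
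- The path is direct, that is, no coordinate jumps in both directions. This fails with probability at most $\sum_i(se^{\lambda_i})(se^{-\lambda_i})=1/100$.

Let $f$ be the density of the path conditioned on $\mathcal E$. It is at most twice the unconditioned density.

Let $S$ be a nonempty set of points of a path in $\mathcal E$, with first point $(x,t)$ and last point $(x',t')$. To bound $\rho(S)$, split a path containing $S$ into three parts.

1. The part up to and including $(x,t)$ integrates to at most
$$\sum_{\xi\in\{\pm e_i\}}e^{\lambda\cdot\xi}\,\mathbb P(X_t=x-\xi)\le D/|U|.$$
Indeed, the law of $X_t$ is a convolution with the uniform law on $U$, so its atoms are at most $1/|U|$.

2. The part from $(x,t)$ to $(x',t')$ has density $e^{\lambda\cdot(x'-x)-D(t'-t)}\le e^{2a}$ and volume at most $w(S)$.

3. The remaining part integrates to at most 1.

Thus $\rho(S)\le2De^{2a}w(S)/|U|$. Lemma 6 gives $\sum_Sw(S)=O(d)$, so $\sum_S\rho(S)=O(1/d)$. By Lemma 5, some path in $\mathcal E$ is open with probability $1-O(1/d)$. Its endpoint $x$ satisfies $\lambda\cdot x\ge Ds-a$.

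Return to the process started at the origin, and let $\Xi=\max\{\lambda\cdot x:x\in\mathcal R_{\delta+s}\}\ge0$. Both $a/(Ds)$ and $\delta/s$ are $O(\varepsilon_d)$, so
$$\mathbb E\,\Xi\ge(1-C\varepsilon_d)D(\delta+s).$$
Restart from a maximizing vertex after each interval of length $\delta+s$. The gains are i.i.d. copies of $\Xi$. The law of large numbers and the shape theorem now give (6).

### 4.3 General weights

Use the coupling of §3.5, and let $\gamma$ be the a.s. unique $\omega$-optimal path. Given the other weights, $\mathbf 1_{e\in\gamma}$ is nonincreasing in $\omega_e$, while $\phi(\omega_e)$ is nondecreasing. Chebyshev's association inequality gives
$$\mathbb E[\phi(\omega_e);\ \omega_e>x_0,\ e\in\gamma]\le\mathbb E[\phi(\omega_e)\mid\omega_e>x_0]\ \mathbb P(\omega_e>x_0,\ e\in\gamma).$$
Sum over $e$ and use (5). The time constants for the $F$-weights, the exponential weights and the truncated weights then satisfy
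$$\mu^F\le(1+\varepsilon)\mu+C_\varepsilon(\mu-\tilde\mu),$$
with $C_\varepsilon$ independent of $d$.

Let $\|\cdot\|$ be the norm with unit ball $\mathcal K_d$. By §4.2, $\mu\le(1+o(1))\|\cdot\|$, and by §4.1, $\tilde\mu\ge(1-o(1))\|\cdot\|$. Hence $\mu^F\le(1+\varepsilon+o(1))\|\cdot\|$. This proves Theorem 3. ∎

## 5. Proof of Theorem 4

We use one external result [M18, Theorem 1.9]: in Richardson's model on the $n$-cube, for any $0\le k_n\le n$, the passage time between two vertices at distance $k_n$ is $\vartheta(k_n/n)+o(1)$ in probability. This identifies $\tau$ for the hypercube, so the last part of Theorem 4 follows from the general formulas.

It also extends Theorem 1, in the present setting, to $\pi$ concentrated on the diagonal. There $\tau(\pi)=0$, as a constant chain shows. Two vertices that differ in $o(n)$ coordinates can be linked by at most $q$ pairs, each at distance $o(n)$ in an embedded $n$-cube. So their passage time tends to 0.

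Convergence therefore holds along every convergent sequence of types. Every $\pi$ is a limit of types, so a diagonal argument shows that $\tau$ is continuous. Compactness then gives, for each $\varepsilon>0$,
$$\sup_{u,v}\mathbb P\big(|T(u,v)-\tau(\pi_{uv})|>\varepsilon\big)\to0.\tag{7}$$

### 5.1 All delays occur at the endpoints

**Lemma 9.** *For every $\varepsilon>0$ there is an $R$ such that the following holds whp. For all $u,v$ and all connected sets $U\ni u$ and $U'\ni v$ of size $R$,*
$$\min_{x\in U,\,y\in U'}T(x,y)\le\tau(\pi_{uv})+8\varepsilon.$$

*Proof.* Fix $u$, $v$, $U=\{x_1,\dots,x_R\}$ and $U'=\{y_1,\dots,y_R\}$. For each letter of $V$ fix a neighbour in $G$. Let $x[S]$ denote $x$ with each coordinate in $S$ replaced by its chosen neighbour.

Set aside the at most $2R$ coordinates on which $U$ or $U'$ is not constant. Split the others into $W_0,W_1,W_2$ with $|W_1|=|W_2|=\lceil n^{2/3}\rceil$.

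A *route* is a pair $k=(r,i)\in[R]\times W_0$. Give the routes distinct two-element sets $S_k\subseteq W_1$, and distinct two-element sets $S'_k\subseteq W_2$. Put
$$a_k=x_r[\{i\}\cup S_k],\qquad b_k=y_r[\{i\}\cup S_k'].$$
Let $c_k$ agree with $a_k$ on $W_1$ and with $b_k$ elsewhere. Route $k$ visits $x_r,a_k,c_k,b_k,y_r$ in this order.

Join $x_r$ to $a_k$, and $y_r$ to $b_k$, by three-edge paths that change coordinate $i$ first. Among the paths starting in $U$, every vertex after the first determines $k$, so these paths are edge-disjoint. The same holds for $U'$. Each route therefore shares such edges with at most six others, and we can keep $N=\lceil Rn/14\rceil$ routes that share none.

Let $\eta=(1-e^{-\varepsilon})^6$. By Chernoff's bound, except with probability $e^{-\eta N/8}$, at least $\eta N/2$ of these routes have all their end edges of weight at most $\varepsilon$.

The vertices $a_k$ and $c_k$ lie in the copy of $G^{n-|W_1|}$ obtained by freezing their $W_1$-coordinates. These copies are disjoint, and the type of $(a_k,c_k)$ in its copy is $\pi_{uv}+o(1)$. By (7), the events that their passage time within the copy exceeds $\tau(\pi_{uv})+\varepsilon$ have probability $o(1)$, and they are independent. The probability that at least $\eta N/4$ of them occur is at most $2^N(o(1))^{\eta N/4}\le e^{-N}$.

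The same argument, with $W_2$ frozen, applies to the events that passage from $c_k$ to $b_k$ takes more than $\varepsilon$. Those two vertices differ in only $o(n)$ coordinates.

So, except with probability $3e^{-\eta N/8}$, some route has weight at most $\tau(\pi_{uv})+8\varepsilon$. There are at most $q^{2n}n^{O(1)}$ choices of $u,v,U,U'$. Since $\eta$ does not depend on $R$, a union bound applies when $R$ is large. ∎

### 5.2 Upper bounds

Let $\sigma(v)$ be the time at which the first-passage ball around $v$ reaches size $R$. By Lemma 9, whp
$$T(u,v)\le\tau(\pi_{uv})+\sigma(u)+\sigma(v)+8\varepsilon\qquad\text{for all }u,v.\tag{8}$$

While this ball has between $2$ and $R-1$ vertices, it has at least $2(\deg v-R\Delta-R)\ge\deg v$ boundary edges. Hence $\sigma(v)\deg v$ is dominated by a sum of $R-1$ standard exponentials.

Put $\xi(v)=\sigma(v)\deg(v)/n$. Then $\mathbb P(\xi(v)>x)\le n^{O(1)}e^{-nx}$ for bounded $x$. If $\operatorname{dist}(u,v)>2R$, then $\xi(u)$ and $\xi(v)$ are independent, and their sum obeys the same bound.

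For the covering time, note that $\sigma(u_n)\to0$ in probability. A union bound over type classes shows that whp every $v$ satisfies $\xi(v)\le H(\pi)-H(\pi^1)+\varepsilon$, where $\pi=\pi_{u_nv}$. Now (8) and the continuity of $\tau$ give the upper bound $\mathsf c(\nu)$.

For the diameter, the same union bound shows that whp, for all $u,v$ and with $\pi=\pi_{uv}$,
$$\xi(u)\le H(\pi^1)+\varepsilon,\qquad\text{and}\qquad \xi(u)+\xi(v)\le H(\pi)+\varepsilon\ \text{ if }\operatorname{dist}(u,v)>2R.$$
Order a distant pair so that $d_1=\deg\pi^1\le d_2=\deg\pi^2$. Then
$$\sigma(u)+\sigma(v)=\Big(\frac1{d_1}-\frac1{d_2}\Big)\xi(u)+\frac{\xi(u)+\xi(v)}{d_2}\le\frac{H(\pi^1)}{d_1}+\frac{H(\pi)-H(\pi^1)}{d_2}+\varepsilon.$$
With (8), this is the required bound.

For pairs within distance $2R$, (8) gives $T(u,v)\le2\max_{\nu'}H(\nu')/\deg\nu'+O(\varepsilon)$. The main term is at most the claimed limit, as the choice $\pi=\nu'\otimes\nu'$ shows.

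### 5.3 Lower bounds

Let $\mathcal V$ be a set of $e^{n(\kappa+o(1))}$ vertices with common degree $n(\bar d+o(1))$. Let $X_v$ denote either $T(u_n,v)$ or $\max_wT(v,w)$. Suppose that $X_v\ge x-o(1)$ in probability, uniformly over $v\in\mathcal V$. We claim that, in probability,
$$\max_{v\in\mathcal V}X_v\ge x+\kappa/\bar d-o(1).\tag{9}$$

We may assume $\kappa>0$ and $u_n\notin\mathcal V$. Fix $0<s<\kappa/\bar d$. Call $v$ *slow* if all its edges have weight above $s$, and let $N$ count the slow vertices of $\mathcal V$. Then $\mathbb EN\to\infty$.

Slowness is independent at nonadjacent vertices. At adjacent vertices the joint probability is $e^s$ times the product. Thus $\operatorname{Var}N=O(\mathbb EN)$, and whp $N\ge\mathbb EN/2$.

A nontrivial self-avoiding path ending at $v$ uses exactly one edge at $v$. By memorylessness, the law of $X_v$ given that $v$ is slow is therefore the unconditional law of $s+X_v$. So the expected number of slow vertices with $X_v<s+x-\varepsilon$ is $o(\mathbb EN)$. By Markov's inequality, whp some slow vertex has $X_v\ge s+x-\varepsilon$. This proves (9).

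For the covering time, choose types $\pi_n$ that have the letter frequencies of $u_n$ as first marginal and converge to a maximizer in $\mathsf c(\nu)$. Apply (9) and (7) with $\mathcal V=\{v:\pi_{u_nv}=\pi_n\}$ and $X_v=T(u_n,v)$.

For the diameter, let $\mathcal V$ be a type class whose letter frequencies tend to $\nu'$. Apply (9) with $X_v=\max_wT(v,w)$ and $x=\mathsf c(\nu')$. This proves Theorem 4. ∎
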